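\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SI}{\mathcal{I}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\newcommand{\vn}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{The gradient flow for affine area on convex hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The affine mean curvature flow is the fourth-order gradient flow of affine surface area. We prove that in $\R^4$ it never becomes singular: every smooth closed hypersurface of positive curvature evolves for all time and keeps positive curvature. The companion gradient flow of the affine isoperimetric ratio takes every such hypersurface to an ellipsoid, exponentially fast. Both flows can be started from any convex body and smooth it instantly. The main step is a differential inequality for the $L^2$-norm of the affine mean curvature which needs no smallness or symmetry.
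\end{abstract}
\maketitle

\section{Introduction}

Let $K\subset\R^4$ be a convex body whose boundary $M$ is an \emph{ovaloid}, that is, smooth with positive Gauss curvature. Write $f$ for the reciprocal of the Gauss curvature as a function of the outer normal $\theta\in\S^3$, and $V$ for the volume of $K$. The affine area and the affine isoperimetric ratio are
\[
\SA=\int_{\S^3}f^{4/5}\,d\theta=\int_M d\mu\,,\qquad \SI=\SA V^{-3/5}\,.
\]
Let $\xi$ be the inward affine normal and $H$ the sum of the affine principal curvatures. Measure a variation $-F\xi$ of the position vector $X$ by $\int F^2d\mu$. Up to a change of the time variable, the flows of steepest ascent for $\SA$ and for $\SI$ are then
\begin{align}
\partial_tX&=-H\xi\,,\tag{AF}\label{AF}\\
\partial_tX&=-(H-\bar H)\xi\,,\qquad \bar H=\frac{3\SA}{4V}\,.\tag{IF}\label{IF}
\end{align}
The first is the \emph{affine mean curvature flow}. Both are quasilinear parabolic equations of fourth order, and both degenerate when a Euclidean principal curvature tends to zero or infinity. Ellipsoids are stationary under \eqref{IF}. Under \eqref{AF} they expand like $t^{5/16}$.

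Fourth-order flows have no maximum principle, and they commonly destroy convexity \cite{Blatt,GI}. Andrews \cite{A99} discovered that the planar version of \eqref{AF} is an exception: each smooth strictly convex closed curve flows forever and approaches an expanding ellipse. O'Donnell, Wheeler and Wheeler \cite{OWW} showed that the gradient flow of entropy avoids singularities in the same way, even from rough data. A centro-equiaffine example was given recently by Jiang, Pan and Zhang \cite{JPZ}. All of these theorems concern curves, and we know of no published global existence theorem for \eqref{AF} with general data in higher dimension. The Calabi flow, whose torus-invariant form resembles these equations, shows that dimension matters. It exists for all time on K\"ahler surfaces \cite{CLWZ} and can become singular on $\mathbb{CP}^{10}$ \cite{OAI}, while complex dimension three is listed as open in \cite{CLWZ}.

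Two difficulties appear for hypersurfaces of dimension $n=3$. First, $\SA$ and $\int H\,d\mu$ scale like $V^{n/(n+2)}$ and $V^{(n-2)/(n+2)}$. Both are now supercritical, so they do not detect concentration at small scales. The energy
\[
\SW=\int_M H^2\,d\mu
\]
scales like $V^{(n-4)/(n+2)}$, and three is the last dimension in which it is subcritical. Second, there is no formal reason for $\SW$ to stay bounded. In \cite{OWW} the $L^2$-norm of the speed decreases because the energy is convex and the inner product is fixed. Here the measure $d\mu$ moves, and this produces terms of either sign that are as large as the dissipation.

We show that the dissipation wins nevertheless. Throughout, $c$ and $C$ are positive constants, absolute unless a dependence is indicated, and $\SI_0$ is the value of $\SI$ on ellipsoids.

\begin{thm}\label{TMmain}
Let $K_0\subset\R^4$ be bounded by an ovaloid. Each of \eqref{AF} and \eqref{IF} has a unique smooth solution by ovaloids $\partial K_t$ starting from $\partial K_0$, and it exists for all $t\ge0$.
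\begin{itemize}
\item[(i)] Under \eqref{IF}, $K_t$ converges exponentially fast in $C^\infty$ to an ellipsoid.
\item[(ii)] Under \eqref{AF}, for $t\ge V(K_0)^{4/5}$ we have $ct^{5/4}\le V(K_t)\le Ct^{5/4}$, and $\partial K_t$ is an affine image of a member of a $C^\infty$-compact set of ovaloids that does not depend on $K_0$.
\item[(iii)] There is an absolute $\eta_0>0$ such that, if $\SI(K_0)\ge\SI_0-\eta_0$, then under \eqref{AF} the rescaling $t^{-5/16}K_t$ converges in $C^\infty$ to an ellipsoid.
\end{itemize}
If $K_0$ is any compact convex set with interior, each flow has a smooth solution by ovaloids for $t\in(0,\infty)$ that tends to $K_0$ in Hausdorff distance as $t\searrow0$. Statements \textup{(i)} and \textup{(ii)} hold for these solutions.
\end{thm}

The theorem rests on the following estimate.

\begin{thm}\label{TMkey}
Along any smooth solution of \eqref{AF} or \eqref{IF} by ovaloids in $\R^4$,
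\[
\frac{d}{dt}\SW\le -c\,V^{-3/5}\SW^2+C\,V^{-1}\,.
\]
\end{thm}

\begin{rmk}
Polytopes are admissible initial data, but we do not prove uniqueness for non-smooth data. We also do not know whether the hypothesis on $\SI(K_0)$ in (iii) can be dropped, as it can for curves. No other part of Theorem \ref{TMmain} uses it.
\end{rmk}

To prove Theorem \ref{TMkey} we add an explicit divergence to the dissipation so that the integrand becomes positive. This strategy is familiar from thin-film equations; see Bernis \cite{Bernis}, J\"ungel and Matthes \cite{JM}, and Hilder and Jansen \cite{HJ}. Integral formulae for the second variation of affine area go back to Calabi \cite{Calabi}. Our vector field has two special features. It is built from the affine support function, although the quantity being estimated is translation invariant. It is also defined differently according to the sign of $H$.

Section \ref{SCprelim} collects the affine geometry and the evolution equations. Section \ref{SCfund} proves Theorem \ref{TMkey}, using an algebraic inequality that is verified in Appendix \ref{SCalg}. In Section \ref{SCglobal} we show that a bound for $\SW$ controls all principal curvatures modulo affine maps. We deduce global existence there and treat rough data. Section \ref{SCresc} proves convergence.

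\section{Preliminaries}\label{SCprelim}

Our references are \cite{NS} for affine differential geometry and \cite{Schneider} for convex bodies. The Blaschke metric $g=\IP{\cdot}{\cdot}$, the induced connection $\nabla$ and the affine shape operator $S$ are defined by
\[
D_UZ=\nabla_UZ+\IP{U}{Z}\xi\,,\qquad D_U\xi=-SU\,,\qquad H=\tr S\,.
\]
The conjugate connection is defined by $U\IP{Y}{Z}=\IP{\nabla_UY}{Z}+\IP{Y}{\nabla^*_UZ}$. Both connections are torsion free and preserve the volume form $d\mu$ of $g$, so $\dv Z=\tr\nabla Z=\tr\nabla^*Z$. Their Ricci tensors are $Hg-S$ and $2S$ respectively. For a gradient field $Z$, both $\nabla Z$ and $\nabla^*Z$ are self-adjoint. The Ricci identity and the Codazzi equation give
\begin{align}
\dv(\nabla_UZ-U\dv Z)&=\tr(\nabla U\,\nabla Z)-\dv U\dv Z+H\IP{U}{Z}-\IP{SU}{Z}\,,\label{EQb1}\\
\dv(\nabla^*_UZ-U\dv Z)&=\tr(\nabla^*U\,\nabla^*Z)-\dv U\dv Z+2\IP{SU}{Z}\,,\label{EQb2}\\
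\dv(SZ)&=\tr(S\,\nabla Z)+\IP{\grad H}{Z}\,.\label{EQcod}
\end{align}

We parametrise $M$ by its normal. Let $h$ be the support function, $\bar\nabla$ the connection of $\S^3$, and $\mathfrak r[u]=\bar\nabla^2u+uI$. With $\mathfrak r=\mathfrak r[h]$ we have
\[
X=h\theta+\bar\nabla h\,,\quad f=\det\mathfrak r\,,\quad g=f^{1/5}\mathfrak r\,,\quad d\mu=f^{4/5}d\theta\,,\quad \xi\cdot\theta=-f^{-1/5}\,.
\]
For a function $F$, the vector $-F\xi+\grad F$ has normal component $u=Ff^{-1/5}$, and its differential $\nabla\grad F+FS$ is tangential. It therefore equals $u\theta+\bar\nabla u$, and
\begin{equation}\label{EQL}
L[F]:=\nabla\grad F+FS=\mathfrak r^{-1}\mathfrak r[Ff^{-1/5}]\,,\qquad \tr L[F]=\Delta F+HF\,.
\end{equation}

Place the origin inside $K$. The \emph{affine support function} $\rho=hf^{1/5}$ satisfies $L[\rho]=I$, and
\begin{equation}\label{EQrho}
\int\rho\,d\mu=4V\,,\qquad \int H\rho\,d\mu=3\SA\,,\qquad \int\rho^{-4}d\mu=\int_{\S^3}h^{-4}d\theta\,.
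\end{equation}
By John's theorem some affine image of $K$ lies between the balls $B_1$ and $B_4$. We call such an image \emph{normalised}. With the origin at the centre of the John ellipsoid, \eqref{EQrho} and H\"older's inequality give
\begin{equation}\label{EQjohn}
\int\rho^{-4}d\mu\le CV^{-1}\,,\qquad \SA\le CV^{3/5}\,,\qquad \bar H\le CV^{-2/5}\,.
\end{equation}

Up to tangential reparametrisation, the two flows are
\begin{equation}\label{EQflow}
h_t=f^{-1/5}F\,,\qquad F=H-\lambda\bar H\,,\qquad H=\tr\big(\mathfrak r^{-1}\mathfrak r[f^{-1/5}]\big)\,,
\end{equation}
with $\lambda=0$ for \eqref{AF} and $\lambda=1$ for \eqref{IF}. Written out, this is
\begin{equation}\label{EQpde}
h_t=-\tfrac15f^{-2/5}\mathfrak r^{ij}\mathfrak r^{kl}\bar\nabla_{ijkl}h+\bar\nabla\mathfrak r*\bar\nabla\mathfrak r+e(h,\mathfrak r)-\lambda\bar Hf^{-1/5}\,,
\end{equation}
where $e$ is smooth and the quadratic term has coefficients smooth in $\mathfrak r>0$. The equation is parabolic, and $\bar H$ is a smooth function of $h\in C^2$. Hence smooth data have a unique smooth solution for a short time \cite[Chapter 8]{Lunardi}.

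An affine map of determinant $d$ takes solutions to solutions if time is multiplied by $|d|^{4/5}$. The quantities
\[
\SI\,,\qquad w=V^{1/5}\SW\,,\qquad \tau=\int_0^tV^{-4/5}\,dt'
\]
are invariant under all affine maps.

\begin{lem}\label{LMevo}
Along \eqref{EQflow} we have $V'=\int F\,d\mu$, $\SA'=\frac45\int HF\,d\mu$, and
\[
\SW'=-\frac25\int\Big[(\Delta H-H^2)(\Delta F+HF)+5H\IP{S}{L[F]}\Big]d\mu\,.
\]
\end{lem}
\begin{proof}
The first formula is $V'=\int h_tf\,d\theta$. By \eqref{EQL}, $\mathfrak r^{-1}\mathfrak r_t=L[F]$. Put $\ell=\Delta F+HF$. Then $f_t=\ell f$ and $(d\mu)_t=\frac45\ell\,d\mu$, which gives the second formula. Differentiating $S=\mathfrak r^{-1}\mathfrak r[f^{-1/5}]$ gives $S_t=-L[F]S-\frac15L[\ell]$, so
\begin{equation}\label{EQHt}
H_t=-\IP{S}{L[F]}-\tfrac15(\Delta\ell+H\ell)\,.
\end{equation}
Insert this in $\SW'=\int(2HH_t+\frac45H^2\ell)\,d\mu$ and integrate by parts.
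\end{proof}

For a self-adjoint $E$ write $\mathring E=E-\frac13(\tr E)I$ and $TE=E-(\tr E)I$. Set
\begin{gather*}
\eps=1/\rho\,,\qquad p=-\grad\log\rho\,,\qquad P=|p|^2\,,\qquad q=\grad H\,,\qquad s=\IP{p}{q}\,,\\
B=\nabla q\,,\qquad B^*=\nabla^*q\,,\qquad a=\Delta H=\tr B=\tr B^*\,.
\end{gather*}
The equation $L[\rho]=I$ is the first of the relations
\begin{equation}\label{EQric}
\nabla p=S+p\otimes p-\eps I\,,\qquad \nabla^*p=S^*+p\otimes p-\eps I\,.
\end{equation}
The second is the definition of $S^*$, a self-adjoint operator with trace $H$.

\begin{lem}\label{LMid}
We have $\grad\eps=\eps p$, $\dv p=H+P-3\eps$, and
\begin{align*}
\grad P&=(S+S^*)p+2Pp-2\eps p\,,\\
\grad s&=B^*p+Sq+sp-\eps q\,,\\
\dv(TB^*p)&=\IP{TB^*}{S^*}+\IP{TB^*p}{p}+2\IP{Sp}{q}+2\eps a\,,\\
\dv(TS^*p)&=\IP{TS^*}{S^*}+2\IP{TS^*p}{p}+2\IP{Sp}{p}+2\eps H\,,\\
\dv(TSp)&=\IP{TS}{S}+\IP{TSp}{p}+2\eps H\,.
\end{align*}
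\end{lem}
\begin{proof}
The gradients and $\dv p$ follow from \eqref{EQric} and the definition of $\nabla^*$. The formula for $\dv(TB^*p)$ is \eqref{EQb2} with $U=p$, $Z=q$. For the next one take $U=Z=p$ in \eqref{EQb2}, and use $\nabla^*_pp-p\dv p=TS^*p+2\eps p$ and $\dv(\eps p)=\eps(H+2P-3\eps)$. The last follows from \eqref{EQcod}.
\end{proof}

At a point where $P=1$ we use an orthonormal frame with $e_1=p$, and write $q=(s,\mathsf z)$ and
\begin{equation}\label{EQblocks}
S^*=\begin{pmatrix}H-x&\mathsf x^T\\ \mathsf x&\frac x2I+\mathsf X\end{pmatrix},\quad
S=\begin{pmatrix}H-y&\mathsf y^T\\ \mathsf y&\frac y2I+\mathsf Y\end{pmatrix},\quad
\mathring B^*=\begin{pmatrix}-b&\mathsf b^T\\ \mathsf b&\frac b2I+\mathsf B\end{pmatrix}.
\end{equation}
Here $\mathsf x,\mathsf y,\mathsf z,\mathsf b\in\R^2$, and $\mathsf X,\mathsf Y,\mathsf B$ are trace-free symmetric $2\times2$ matrices. Our pointwise inequalities are algebraic. They are homogeneous when $p$ has weight $1$, the quantities $H,S,S^*,\eps$ have weight $2$, $q$ has weight $3$, and $B^*$ has weight $4$. By scaling and continuity it is enough to prove them when $P=1$.

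\section{Fundamental estimates}\label{SCfund}

We begin by showing that $\SW$ controls the gradient of $\log\rho$ in $L^4$.

\begin{lem}\label{LMP}
For every ovaloid and every interior origin,
\[
\int(P^2+|S|^2)\,d\mu\le C\int(H^2+\eps^2)\,d\mu\,.
\]
\end{lem}
\begin{proof}
Let $Y_0=Pp+\frac13TS^*p+TSp$. When $P=1$, Lemma \ref{LMid} gives
\begin{align*}
\dv Y_0={}&\tfrac{23}{54}+\tfrac12\big(x-\tfrac53\big)^2+\tfrac32\big(y-\tfrac89\big)^2+\tfrac13\big(2|\mathsf x|^2+|\mathsf X|^2\big)+2|\mathsf y|^2+|\mathsf Y|^2\\
&+H\big(\tfrac{11}3-\tfrac23x-2y\big)+\eps\big(\tfrac83H-5\big)\,.
\end{align*}
Hence $\dv Y_0\ge c(P^2+|S|^2)-C(H^2+\eps^2)$ everywhere. Now integrate.
\end{proof}

Taking $F=H$ in Lemma \ref{LMevo} gives $\SW'=-\frac25\SD$, where
\[
\SD=\int\big(a^2-H^4+5H^2|S|^2+5H\IP{S}{B}\big)\,d\mu\,.
\]
Our first step is to collect all occurrences of $B$ in a square.

\begin{lem}\label{LMD}
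Set
\[
\Phi=\tfrac16a^2+\tfrac{21}{20}|\mathring B^*|^2+\tfrac{11}5H^2a+\tfrac23H^4+\tfrac{16}5H^2|\mathring S|^2+\tfrac{19}{10}\big(\IP{B^*p}{q}+as+s^2\big)\,.
\]
Then
\[
\SD=\int\Big(\Phi+\tfrac15|\mathring B+3H\mathring S|^2+\tfrac{19}{10}\eps H(a+s)\Big)d\mu\,.
\]
\end{lem}
\begin{proof}
Let $\Gamma=\int\IP{Sq}{q}\,d\mu$, and note that $\int H|q|^2d\mu=-\frac12\int H^2a\,d\mu$. From \eqref{EQcod} and \eqref{EQb1},
\[
\int H\IP{S}{B}\,d\mu=\frac12\int H^2a\,d\mu-\Gamma\,,\qquad \int|B|^2d\mu=\int\big(a^2+\tfrac12H^2a\big)d\mu+\Gamma\,.
\]
Therefore
\begin{align*}
\SD&=\int\big(a^2+\tfrac52H^2a+\tfrac23H^4+5H^2|\mathring S|^2\big)d\mu-5\Gamma\,,\\
\int|\mathring B+3H\mathring S|^2d\mu&=\int\big(\tfrac23a^2+\tfrac32H^2a+9H^2|\mathring S|^2\big)d\mu-5\Gamma\,.
\end{align*}
Subtract one fifth of the second line from the first. This leaves $-4\Gamma$, which we express in two ways. By \eqref{EQb2} with $U=Z=q$, and by integrating $\dv(sq)$,
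\[
-2\Gamma=\int\big(|\mathring B^*|^2-\tfrac23a^2\big)d\mu\,,\qquad -\Gamma=\int\big(\IP{B^*p}{q}+as+s^2-\eps|q|^2\big)d\mu\,.
\]
Take $\frac{21}{20}$ of the first and $\frac{19}{10}$ of the second. Finally, $-\int\eps|q|^2d\mu=\int\eps H(a+s)\,d\mu$.
\end{proof}

The function $\Phi$ has no sign. We correct it with the two vector fields
\begin{equation}\label{EQY}
Y_\pm=\alpha\,p+\beta\,q+\kappa Hs\,p+\delta H\,TB^*p+\omega^*\,TS^*p+\omega\,TSp\,,
\end{equation}
whose coefficients are as follows. All decimals in this paper are exact.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
 & Y_+ & Y_-\\ \hline
\alpha&0.35P^3+1.4HP^2+2.7H^2P-0.3H^3&0.35P^3+0.2HP^2+1.2H^2P-1.4H^3\\
\beta&2.5HP+0.3H^2&1.5HP-0.4H^2\\
\kappa&0.1&1.9\\
\delta&2.5&1.6\\
\omega^*&0.1P^2+0.4HP+1.85H^2&0.1P^2+0.65H^2\\
\omega&0.3P^2+0.8HP-2.9H^2&0.3P^2-3.1H^2
\end{array}
\]
Expanding by the product rule and Lemma \ref{LMid}, we obtain $\dv Y_\pm=G_\pm+\eps G'_\pm$, where $G_\pm$ and $G'_\pm$ are polynomials in $p,q,S,S^*,B^*$. Put
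\[
\Omega=|B^*|+|p||q|+(|H|+P)(|S|+|S^*|+P)\,.
\]
Then $(|H|+P)^2\le C\Omega$. Inspection of the $\eps$-terms in Lemma \ref{LMid} shows that
\begin{equation}\label{EQerr}
|G'_\pm|+|H(a+s)|\le C(|H|+P)\Omega\le C\Omega^{3/2}\,.
\end{equation}

\begin{prop}\label{PNalg}
Where $\pm H\ge0$ we have $\Phi+G_\pm\ge c\,\Omega^2$.
\end{prop}

The proof is in Appendix \ref{SCalg}.

\begin{proof}[Proof of Theorem \ref{TMkey}]
The inequality is scale invariant, so let $V=1$ at the time considered, and choose the origin as in \eqref{EQjohn}. The table shows that $Y_+-Y_-=HZ$ for a smooth vector field $Z$. Thus $Y=Y_-+\max\{H,0\}Z$ is Lipschitz. Its divergence equals $\dv Y_+$ on $\{H>0\}$, equals $\dv Y_-$ almost everywhere on $\{H\le0\}$, and has integral zero. Add it to the integrand in Lemma \ref{LMD}. Proposition \ref{PNalg}, \eqref{EQerr}, Young's inequality and \eqref{EQjohn} give
\begin{equation}\label{EQcoercive}
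\SD\ge\int\big(c\,\Omega^2-C\eps\,\Omega^{3/2}\big)d\mu\ge\frac c2\int\Omega^2d\mu-C\int\eps^4d\mu\ge\frac c2\int\Omega^2d\mu-C\,.
\end{equation}
By Lemma \ref{LMevo},
\[
\SW'=-\tfrac25\SD+\tfrac25\lambda\bar H\int\big(Ha-H^3+5H|S|^2\big)d\mu\,.
\]
The last integrand is at most $C\Omega|S|$. Moreover $\bar H\le C$, and $\int|S|^2d\mu\le C(\SW+1)$ by Lemma \ref{LMP} and \eqref{EQjohn}. Hence \eqref{EQcoercive} yields $\SW'\le-c\int\Omega^2d\mu+C\SW+C$. Since $\SW^2\le\SA\int H^4d\mu\le C\int\Omega^2d\mu$, we conclude that $\SW'\le-c\SW^2+C$.
\end{proof}

\begin{cor}\label{CYw}
Along either flow, for $0\le\tau_1<\tau$,
\[
w(\tau)\le C(1+1/\tau)\,,\qquad w(\tau)\le\max\{w(\tau_1),C\}\,,\qquad \Big|\log\frac{V(\tau)}{V(0)}\Big|\le C(\tau+\sqrt\tau)\,.
\]
\end{cor}
\begin{proof}
By \eqref{EQjohn},
\begin{equation}\label{EQspeed}
\Big|\frac{d}{d\tau}\log V\Big|\le V^{-1/5}\int|F|\,d\mu\le C(1+\sqrt w)\,.
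\end{equation}
With Theorem \ref{TMkey} this gives $dw/d\tau\le-cw^2+C$, and the first two bounds follow. For the third, insert the first in \eqref{EQspeed} and integrate.
\end{proof}

\section{Global analysis and rough data}\label{SCglobal}

We now convert the bound on $\SW$ into pointwise bounds. No Sobolev constant for $g$ is available in advance, so we work on sections of convex functions.

Let $v$ be a convex function on $\R^4$ with tangent affine function $l$ at $x_0$. Suppose that the section $\Sigma_k=\Sigma_k(x_0)=\{v-l\le k\}$ is compact, and that $v$ is smooth with $D^2v>0$ near it. Write $|d\psi|_v^2=v^{ij}\psi_i\psi_j$. Let $\Sigma_k'$ be the dilate of $\Sigma_k$, about the centre of its John ellipsoid, that has volume $\frac{199}{200}|\Sigma_k|$. Convexity gives $|\Sigma_{k/j}|\ge j^{-4}|\Sigma_k|$ for $j\ge1$. Aleksandrov's maximum principle \cite{Figalli} gives
\begin{equation}\label{EQalex}
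|\Sigma_k|\ge c\,k^2\big(\sup\nolimits_{\Sigma_k}\det D^2v\big)^{-1/2}\,.
\end{equation}
The Poincar\'e inequality in the next proof follows an idea of Maldonado \cite{Mal}.

\begin{lem}\label{LMmorrey}
For Lipschitz $\psi$, and with $k_j=2^{-j}k$,
\[
\frac1{|\Sigma_k'|}\int_{\Sigma_k'}|\psi-\psi(x_0)|\le C\sum_{j\ge0}\bigg(\frac{k_j^2}{|\Sigma_{k_j}|}\int_{\Sigma_{k_j}}|d\psi|_v^4\bigg)^{1/4}.
\]
\end{lem}
\begin{proof}
We first bound the mean oscillation of $\psi$ on $\Sigma'_k$ by $C$ times the term $j=0$. This claim is affine invariant, so assume that the John ellipsoid of $\Sigma_k$ is $B_1$. By convexity $|D(v-l)|\le Ck$ on $\Sigma_k'$, and so $\int_{\Sigma_k'}\tr D^2v\le Ck$. Since $|D\psi|^2\le(\tr D^2v)|d\psi|_v^2$, the claim follows from the Euclidean $L^1$ Poincar\'e inequality and H\"older's inequality.

The same bound holds for each $k_j$. The sets $\Sigma'_{k_j}$ and $\Sigma'_{k_{j+1}}$ share a volume of at least $(\frac1{16}-\frac1{100})|\Sigma_{k_j}|$. So the means of $\psi$ over them differ by at most $C$ times the sum of the two mean oscillations. These means tend to $\psi(x_0)$, and we sum over $j$.
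\end{proof}

\begin{prop}\label{PNcompact}
Let $\partial K$ be an ovaloid with $B_{1/2}\subset K\subset B_5$ and $\SW\le\Lambda$. There are $\sigma\in(0,1)$ and $C$, depending only on $\Lambda$, such that $\vn{h}_{C^{2,\sigma}}\le C$ and $C^{-1}\le\mathfrak r\le C$.
\end{prop}
\begin{proof}
Constants in this proof depend on $\Lambda$. By Lemma \ref{LMP} and \eqref{EQrho}, $\int P^2d\mu\le C$.

Extend $h$ to $\R^4$ with degree one and put $u=h^2/2$. Its Legendre transform $u^*$ is half the square of the gauge of $K$. The map $Du$ sends $r\theta/h(\theta)$ to $rX(\theta)$, and we use $(r,\theta)$ as coordinates on both copies of $\R^4\setminus\{0\}$. Both Hessian metrics equal $dr^2+r^2g/\rho$. Lebesgue measure is $r^3\rho^{-4}dr\,d\mu$ on the domain of $u$ and $r^3\rho\,dr\,d\mu$ on that of $u^*$. In particular
\[
\det D^2u=\rho^5\,,\qquad \det D^2u^*=\rho^{-5}\,,\qquad |d\log\rho|_u^2=|d\log\rho|_{u^*}^2=\rho P/r^2\,.
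\]
Let $v$ be $u$ or $u^*$, let $x_0\in\{r=1\}$, and let $k\le\frac18$. Since $v-l\ge\frac12(r-1)^2$, the section $\Sigma_k$ lies in $\{|r-1|\le\sqrt{2k}\}$. In particular $|Dv(\Sigma_k)|\le C$.

\textbf{Step 1: an upper bound for $\rho$.} Suppose $\rho_1=\max\rho\ge1$. Take $v=u$, let $x_0$ be a maximum point, and put $\psi=\min\{\log(\rho_1/\rho),1\}$. Where $d\psi\ne0$, $\rho$ is comparable to $\rho_1$. So
\[
\int_{\Sigma_k}|d\psi|_u^4\le C\sqrt k\,\rho_1^{-2}\,,\qquad |\Sigma_k|\ge ck^2\rho_1^{-5/2}\,,
\]
the latter by \eqref{EQalex}. By Lemma \ref{LMmorrey}, the mean of $\psi$ on $\Sigma_k'$ is at most $C(k\rho_1)^{1/8}$. For $k=c/\rho_1$ with $c$ small, this shows that $\rho\ge\rho_1/e$ on half of $\Sigma_k'$. Then
\[
C\ge|Du(\Sigma_k)|\ge c\rho_1^5\,k^2\rho_1^{-5/2}\ge c\rho_1^{1/2}\,.
\]

\textbf{Step 2: a lower bound for $\rho$.} Let $\rho_0=\min\rho$. Take $v=u^*$, let $x_0$ be a minimum point, and put $\psi=\min\{\log(\rho/\rho_0),1\}$. Now $\int_{\Sigma_k}|d\psi|_{u^*}^4\le C\sqrt k\,\rho_0^3$ and $|\Sigma_k|\ge ck^2\rho_0^{5/2}$. The mean of $\psi$ on $\Sigma_k'$ is therefore at most $C(k\rho_0)^{1/8}$. Take $k=\frac18$. If $\rho_0$ is small, then $\rho\le e\rho_0$ on half of $\Sigma'_k$, and $C\ge|Du^*(\Sigma_k)|\ge c\rho_0^{-5/2}$. Hence $\rho_0\ge c$.

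\textbf{Step 3: H\"older continuity.} We use Caffarelli's interior theory \cite{Caf1,Caf2,Caf3}; see also \cite[Chapter 4]{Figalli}. It applies to a convex function that is constant on the boundary of a bounded convex domain and has Monge--Amp\`ere density between positive constants. On compact subsets, such a function has a modulus of strict convexity and a $C^{1,\sigma_0}$ bound. It has a local $C^{2,\sigma}$ bound wherever the density is bounded in $C^\sigma$. By Steps 1 and 2 this applies, with uniform constants, to $u$ on $\{r<2\}$.

Lemma \ref{LMmorrey} with $v=u$ and $\psi=\log\rho$ now shows that the mean of $|\psi-\psi(x_0)|$ on $\Sigma_k'(x_0)$ is at most $Ck^{1/8}$, for every $x_0\in\{r=1\}$. Let $x_1\in\{r=1\}$ be close to $x_0$. The tangent affine functions at the two points differ on $\{r<2\}$ by at most $k=C|x_0-x_1|^{\sigma_0}$. Thus
\[
\Sigma_k(x_0)\subset\Sigma_{2k}(x_1)\subset\Sigma_{3k}(x_0)\,,\qquad |\Sigma_{2k}(x_1)|\le81|\Sigma_k(x_0)|\,.
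\]
So $\Sigma'_k(x_0)\cap\Sigma'_{2k}(x_1)$ has volume at least $\frac12|\Sigma_k(x_0)|$. Averaging over this set gives $|\psi(x_0)-\psi(x_1)|\le Ck^{1/8}$.

Therefore $\det D^2u$ is bounded in $C^\sigma$ near $\{r=1\}$, with $\sigma=\sigma_0/8$, and $u$ is bounded there in $C^{2,\sigma}$. This bounds $h$ in $C^{2,\sigma}$. The lower bound for $\mathfrak r$ follows from $\det\mathfrak r=(\rho/h)^5\ge c$.
\end{proof}

\begin{prop}\label{PNglobal}
Each flow exists for all $\tau\ge0$. For $\tau\ge\tau_*>0$ and every $m$, each normalised image of $K(\tau)$ satisfies $\mathfrak r\ge c(\tau_*)$ and $\vn{h}_{C^m}\le C(m,\tau_*)$.
\end{prop}
\begin{proof}
Fix $\tau_1$ with $w(\tau_1)\le\Lambda$, and apply a fixed affine map to normalise $K(\tau_1)$. Constants now depend on $\Lambda$. As long as $B_{1/2}\subset K\subset B_5$, increments of $t$ and $\tau$ are comparable, and Corollary \ref{CYw} and Proposition \ref{PNcompact} apply. They bound $h$ in $C^{2,\sigma}$, $\mathfrak r$ from below, and $h_t$ in $L^2$. By interpolation, $t\mapsto h(t)\in C^2$ is uniformly H\"older continuous. The inclusions therefore persist for a time $c(\Lambda)$, or until the solution ends.

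After decreasing $\sigma$, the coefficients of \eqref{EQpde}, including $\bar H$, are bounded on this interval in the parabolic H\"older norm $C^{\sigma,\sigma/4}$. On a subinterval let $N=1+\vn{h}_{C^{4+\sigma,1+\sigma/4}}$. Interpolation gives
\[
\vn{\bar\nabla\mathfrak r}_\infty\le CN^{(1-\sigma)/2}\,,\qquad \vn{\bar\nabla\mathfrak r}_{C^{\sigma,\sigma/4}}\le CN^{1/2}\,.
\]
The quadratic term in \eqref{EQpde} thus has norm at most $CN^{1-\sigma/2}$. This is sublinear in $N$, so it is absorbed in the interior Schauder estimate by the usual iteration over nested time intervals. Hence $N$ is bounded away from $\tau_1$. Differentiating the equation then bounds all higher norms there.

If the maximal value of $\tau$ were finite, we would take $\Lambda=\max\{w(0),C\}$ and $\tau_1$ close to that value, and so extend the solution. For the uniform bounds, take $\tau_1\ge\tau_*/2$ a small fixed amount before $\tau$, and $\Lambda=C(1+2/\tau_*)$.
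\end{proof}

\begin{cor}\label{CYglobal}
The flow \eqref{AF} exists for all $t\ge0$ and satisfies Theorem \ref{TMmain}\textup{(ii)}.
\end{cor}
\begin{proof}
Since $\SA$ increases, \eqref{EQjohn} bounds $V$ from below. So $t\to\infty$ as $\tau\to\infty$. Integrating $\dv p$ and using \eqref{EQjohn} gives $V'=\int(3\eps-P)\,d\mu\le CV^{1/5}$. Hence $V^{4/5}\le V(0)^{4/5}+Ct$. For $t\ge V(0)^{4/5}$ this gives $V\le Ct^{5/4}$ and $\tau\ge c$, and Proposition \ref{PNglobal} supplies the compact set.

Next, $w\ge c$ on every ovaloid. Indeed, if $K$ is normalised and $\SW\le1$, then Proposition \ref{PNcompact} and \eqref{EQrho} give $c\le3\SA=\int H\rho\,d\mu\le C\SW^{1/2}$. Thus $\SA'=\frac45\SW\ge c(V(0)^{4/5}+t)^{-1/4}$. For $t\ge V(0)^{4/5}$ we obtain $\SA\ge ct^{3/4}$, and so $V\ge ct^{5/4}$.
\end{proof}

\begin{prop}\label{PNrough}
Let $K_0$ be a compact convex set with interior. Each flow has a smooth solution for $\tau\in(0,\infty)$ that tends to $K_0$ in Hausdorff distance as $t\searrow0$. For \eqref{AF} it satisfies Theorem \ref{TMmain}\textup{(ii)}.
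\end{prop}
\begin{proof}
Choose bodies $K^j_0\to K_0$ bounded by ovaloids, and let $K^j(\tau)$ be their flows. Corollary \ref{CYw} bounds their volumes above and below on bounded $\tau$-intervals. The measure $|F|\,d\mu$ is Euclidean normal speed times area. So \eqref{EQspeed} and Corollary \ref{CYw} bound the symmetric difference:
\begin{equation}\label{EQsym}
|K^j(\tau)\,\triangle\,K^j_0|\le CV(K_0)\sqrt\tau\qquad(\tau\le1,\ j\text{ large})\,.
\end{equation}
On convex bodies with interior, the symmetric difference and Hausdorff metrics define the same topology. Hence for small $\tau$ and large $j$ the bodies $K^j(\tau)$ lie between two fixed balls.

For $\tau\ge\tau_*$, Proposition \ref{PNglobal} gives $|\partial_\tau h(\theta)|\le C(\tau_*)(h(\theta)+h(-\theta))$ in normalised position. This inequality is affine invariant, so it holds in the original position too. On bounded $\tau$-intervals it keeps $h$ bounded and the widths bounded below. The normalising maps and their inverses are therefore bounded independently of $j$. By Proposition \ref{PNglobal}, a subsequence converges smoothly on compact subsets of $\S^3\times(0,\infty)$ to a solution by ovaloids. The estimates of Corollaries \ref{CYw} and \ref{CYglobal} pass to the limit, and so does \eqref{EQsym}.
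\end{proof}

\section{The rescaled flow}\label{SCresc}

We use two classical theorems. The affine isoperimetric inequality states that $\SI\le\SI_0$, with equality only for ellipsoids \cite[Section 10.5]{Schneider}. The Blaschke--Deicke theorem states that an ovaloid on which $S$ is a constant multiple of $I$ is an ellipsoid \cite[Chapter III]{NS}.

Put $J=V^{1/5}\int(H-\bar H)^2d\mu$, which is affine invariant. By Lemma \ref{LMevo},
\begin{equation}\label{EQI}
\frac{d\SI}{d\tau}=\frac45V^{1/5}\int(H-\bar H)F\,d\mu\,.
\end{equation}

\begin{lem}\label{LMnear}
For each $\Lambda$ there is an $\eta>0$ with the following property. If $w\le\Lambda$ and $\SI\ge\SI_0-\eta$, then some affine image of $K$ has support function $1+\varphi$ with $\vn{\varphi}_{C^2}\le\frac12$, and
\[
\vn{\varphi}^2_{W^{4,2}}+(\SI_0-\SI)\le CJ\,.
\]
Moreover $d\SI/d\tau\ge\frac12J$ at such a body, for both flows.
\end{lem}
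\begin{proof}
By Proposition \ref{PNcompact} and the equality case of the isoperimetric inequality, an affine image of $K$ is as close as we wish to $B_1$ in $C^2$ when $\eta$ is small. At $B_1$, translations and symmetric linear maps vary the support function by exactly the spherical harmonics of degree at most two. By the implicit function theorem we may therefore assume that $\varphi$ is orthogonal to these harmonics and still small in $C^2$.

Since $\int\varphi\,d\theta=0$, the numbers $\SA$, $V$, $\bar H$ and $\SI$ differ from their values at $B_1$ by $O(\vn{\varphi}_{W^{2,2}}^2)$. Let $\bar\Delta$ be the Laplacian of $\S^3$. Linearising $\rho=hf^{1/5}$, and $H$ by means of \eqref{EQHt}, we find
\[
\rho-1=\tfrac15(\bar\Delta+8)\varphi+R_1\,,\qquad H-\bar H=-\tfrac15(\bar\Delta+3)(\bar\Delta+8)\varphi+R_2\,.
\]
Here $\vn{R_i}_2\le C\vn{\varphi}_{C^2}\vn{\varphi}_{W^{4,2}}$. This follows from the structure of \eqref{EQpde} and the Gagliardo--Nirenberg inequality $\vn{\bar\nabla^3\varphi}_4^2\le C\vn{\varphi}_{C^2}\vn{\varphi}_{W^{4,2}}$.

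On harmonics of degree at least three, $-\bar\Delta\ge15$. This proves the first assertion, and also $\vn{\rho-1}_2\le(\frac1{12}+o(1))\vn{H-\bar H}_2$ as $\eta\to0$. By \eqref{EQrho}, $\int(H-\bar H)\rho\,d\mu=0$. Hence
\[
\bar H\Big|\int(H-\bar H)\,d\mu\Big|=\bar H\Big|\int(H-\bar H)(\rho-1)\,d\mu\Big|\le\big(\tfrac14+o(1)\big)\int(H-\bar H)^2d\mu\,.
\]
Now \eqref{EQI} gives $d\SI/d\tau\ge(\frac35-o(1))J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMmain}]
After Corollary \ref{CYglobal} and Proposition \ref{PNrough}, it remains to prove (i) and (iii) for smooth data, and to show that $t\to\infty$ under \eqref{IF}. The case of rough data in (i) then follows by starting from a positive time.

\textbf{Step 1: the flow reaches the range of Lemma \ref{LMnear}.} Under \eqref{IF}, $d\SI/d\tau=\frac45J$, so $J\to0$ along some sequence $\tau_j\to\infty$. By Proposition \ref{PNglobal}, a subsequence of the normalised bodies converges smoothly to a body bounded by an ovaloid with constant $H$. On that ovaloid, \eqref{EQcod}, $L[\rho]=I$ and \eqref{EQrho} give
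\[
0=\int\dv(TS\grad\rho)\,d\mu=\int\big(\tfrac23H^2\rho-2H-\rho|\mathring S|^2\big)d\mu=-\int\rho|\mathring S|^2d\mu\,.
\]
So the limit is an ellipsoid, and $\SI\nearrow\SI_0$.

Under \eqref{AF}, \eqref{EQI} and \eqref{EQjohn} give $d\SI/d\tau\ge\frac12w-C$. Suppose $\SI(K_0)\ge\SI_0-\eta_0$. Integrating over $[0,\eta_0]$, we find a $\tau_1\le\eta_0$ with $w(\tau_1)\le C$ and $\SI(\tau_1)\ge\SI_0-C\eta_0$. By Corollary \ref{CYw}, $w$ stays below an absolute constant $\Lambda$ after $\tau_1$. Choose $\eta_0$ so that $C\eta_0<\eta(\Lambda)$.

In both cases Lemma \ref{LMnear} applies at some time. It makes $\SI$ nondecreasing, so it applies at all later times.

\textbf{Step 2: exponential decay.} Constants now depend on the solution. The lemma gives $\SI_0-\SI\le Ce^{-c\tau}$, and hence $\int_\tau^\infty J\le Ce^{-c\tau}$. By Proposition \ref{PNglobal}, $|dJ/d\tau|\le C$ for $\tau\ge1$. So $J\le Ce^{-c\tau}$ with a smaller $c$. Interpolating with the $C^m$ bounds, we get $\vn{\varphi}_{C^4}\le Ce^{-c\tau}$.

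\textbf{Step 3: removing the affine maps.} Let $o(\tau)$ be the centroid of $K(\tau)$, let $\tilde h=h-o\cdot\theta$, and put $\zeta=3(1-\lambda)|B_1|^{4/5}$. At $B_1$ we have $\partial_\tau h=\zeta$. In the position given by Lemma \ref{LMnear} we therefore have, for all $\theta$,
\[
|\partial_\tau\log\tilde h-\zeta|\le Ce^{-c\tau}\,,\qquad |\partial_\tau o\cdot\theta|\le Ce^{-c\tau}\tilde h(\theta)\,.
\]
Both statements are affine invariant, so they hold in the original position. Hence $e^{-\zeta\tau}\tilde h$ converges uniformly and exponentially to a positive function. If $\lambda=1$ then $o$ converges exponentially, and if $\lambda=0$ then $e^{-\zeta\tau}o\to0$ exponentially.

The maps that normalise $e^{-\zeta\tau}K$ are thus bounded, together with their inverses. By Proposition \ref{PNglobal} and interpolation, $e^{-\zeta\tau}K$ converges exponentially in every $C^m$. The limit has $\SI=\SI_0$, so it is an ellipsoid. Finally, $dt/d\tau=V^{4/5}$. So $t$ is asymptotic to a positive multiple of $\tau$ when $\lambda=1$, and of $e^{16\zeta\tau/5}$ when $\lambda=0$.
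\end{proof}

\appendix

\section{The pointwise inequality}\label{SCalg}

We prove Proposition \ref{PNalg}. Take $P=1$, use the notation \eqref{EQblocks}, and set
\[
\gamma=2H+2-x-y\,,\qquad z=s+H\,,\qquad \nu=|H|\,.
\]
With $\eps=0$ we have $\grad P=(\gamma,\mathsf x+\mathsf y)$. Subscripts $H$ and $P$ denote partial derivatives of the coefficients in \eqref{EQY}, evaluated at $P=1$.

\textbf{Step 1: splitting.} By Lemma \ref{LMid}, $\Phi+G_\pm=Q_0+Q_1+Q_2$, where the three terms contain the scalar, vector and matrix variables:
\begin{align*}
Q_0={}&\tfrac16a^2+\tfrac{63}{40}b^2+\tfrac{11}5H^2a+\tfrac23H^4+\tfrac{24}5H^2\big(y-\tfrac23H\big)^2+\tfrac{19}{10}\big(\tfrac43a-b+s\big)s\\
&+\alpha(H+1)+\alpha_Hs+\alpha_P\gamma+\beta a+(\beta_Hs+\beta_P\gamma)s\\
&+\kappa\big[s^2+H\big(\tfrac13a-b\big)+H(2H+2-y)s\big]\\
&+\delta\big[\tfrac32Hbx-\big(b+\tfrac23a\big)(s+H+H^2)+2H(H-y)s\big]\\
&+\omega^*\big[\tfrac32x^2-2(H+1)x+2H-2y\big]-(\omega^*_Hs+\omega^*_P\gamma)x\\
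&+\omega\big[\tfrac32y^2-(2H+1)y\big]-(\omega_Hs+\omega_P\gamma)y\,,\\[3pt]
Q_1={}&2.1|\mathsf b|^2+(1.9+\delta)\,\mathsf b\cdot\mathsf z+2\delta H\,\mathsf b\cdot\mathsf x+\beta_H|\mathsf z|^2+2\omega^*|\mathsf x|^2+(6.4H^2+2\omega)|\mathsf y|^2\\
&+(\beta_P+\omega_H^*)\,\mathsf x\cdot\mathsf z+\big(\beta_P+(\kappa+2\delta)H+\omega_H\big)\,\mathsf y\cdot\mathsf z+(\omega_P^*\mathsf x+\omega_P\mathsf y)\cdot(\mathsf x+\mathsf y)\,,\\[3pt]
Q_2={}&1.05|\mathsf B|^2+\delta H\IP{\mathsf B}{\mathsf X}+\omega^*|\mathsf X|^2+(3.2H^2+\omega)|\mathsf Y|^2\,.
\end{align*}
Below, $\mathsf M[\,\cdot\,]$ is the quadratic form of a symmetric matrix $\mathsf M$, and we display only the upper triangle of $\mathsf M$. We abbreviate $R=\frac3{40}(b-\frac43z+Hx-\frac23H^2)^2$.

\textbf{Step 2: the case $H\ge0$.} Insert the coefficients of $Y_+$ and complete the squares in $a$ and $b$:
\[
Q_0=\tfrac16(a+2.6z+2.5H^2)^2+\tfrac32(b-1.4z+1.2Hx-0.8H^2+0.6H)^2+R+\tfrac1{100}\mathsf M_+[x,y,z,1]\,,
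\]
{\small
\[
\mathsf M_+=\begin{pmatrix}
54\nu^2+100\nu+35&60\nu+40&-48\nu-20&-36\nu^3-198\nu^2-230\nu-82.5\\
&45\nu^2+200\nu+105&-90\nu-40&-30\nu^3-245\nu^2-350\nu-137.5\\
&&60\nu+30&122\nu^2+206\nu+70\\
&&&46.5\nu^4+424\nu^3+926\nu^2+825\nu+245
\end{pmatrix}.
\]}%
The leading principal minors of $\mathsf M_+$ are $54\nu^2+100\nu+35$ and
\begin{align*}
&5\,(486\nu^4+3060\nu^3+4729\nu^2+2540\nu+415)\,,\\
&10\,(14580\nu^5+44982\nu^4+65010\nu^3+52953\nu^2+20550\nu+2825)\,,\\
&12.5\,(29160\nu^9+148284\nu^8+218772\nu^7+687938\nu^6+1680780\nu^5\\
&\qquad\quad+2506438\nu^4+2416258\nu^3+1264725\nu^2+306120\nu+25200)\,.
\end{align*}
Next, $Q_1=\frac1{10}\sum_{i=1}^2\mathsf N_+[\mathsf b_i,\mathsf x_i,\mathsf y_i,\mathsf z_i]$, where
\[
\mathsf N_+=\begin{pmatrix}
21&25\nu&0&22\\
&37\nu^2+12\nu+4&6\nu+4&31\nu+2\\
&&6\nu^2+24\nu+12&9\nu+4\\
&&&6\nu+25
\end{pmatrix}.
\]
Its leading principal minors are $21$, $152\nu^2+252\nu+84$, and
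\begin{align*}
&912\nu^4+5160\nu^3+7620\nu^2+4032\nu+672\,,\\
&5472\nu^5+17514\nu^4+21264\nu^3+12316\nu^2+3232\nu+304\,.
\end{align*}
For $Q_2$ we have $4.2\,\omega^*-\delta^2H^2=1.52\nu^2+1.68\nu+0.42$ and $3.2H^2+\omega=0.3\nu^2+0.8\nu+0.3$. All of these polynomials are positive for $\nu\ge0$.

\textbf{Step 3: the case $H\le0$.} With the coefficients of $Y_-$,
\[
Q_0=\tfrac16(a+4.4z+2.2H^2-1.2H)^2+\tfrac32(b-1.1z+0.75Hx-0.5H^2)^2+R+\tfrac1{800}\mathsf M_-[x,y,z,1]\,,
\]
{\small
\[
\mathsf M_-=\begin{pmatrix}
45\nu^2+280&320&50\nu&30\nu^3+120\nu^2+400\nu-660\\
&120\nu^2+840&160\nu&80\nu^3+400\nu^2+880\nu-1100\\
&&640\nu+100&956\nu^2-144\nu+80\\
&&&148\nu^4+1776\nu^3+368\nu^2-2760\nu+1960
\end{pmatrix}.
\]}%
The leading principal minors of $\mathsf M_-$ are $45\nu^2+280$, $200(27\nu^4+357\nu^2+664)$, and
\begin{align*}
&16000\,(216\nu^5-57\nu^4+2856\nu^3+187\nu^2+5312\nu+830)\,,\\
&6400\,(40320\nu^9+12184\nu^8+301848\nu^7-424432\nu^6+4098708\nu^5\\
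&\qquad\quad-3597548\nu^4+8701516\nu^3-4992207\nu^2+1325280\nu+183200)\,.
\end{align*}
The third is positive because $2\nu^4\le\nu^5+\nu^3$. The last bracket equals
\begin{align*}
&40320\nu^9+12184\nu^8+183200+\nu^5(301848\nu^2-424432\nu+1098708)\\
&\quad+\nu^3(3000000\nu^2-3597548\nu+2701516)+\nu(6000000\nu^2-4992207\nu+1325280)\,.
\end{align*}
The three quadratics have negative discriminant, so this is positive too. Next, $Q_1=\frac1{10}\sum_{i=1}^2\mathsf N_-[\mathsf b_i,\mathsf x_i,\mathsf y_i,\mathsf z_i]$, where
\[
\mathsf N_-=\begin{pmatrix}
21&-16\nu&0&17.5\\
&13\nu^2+4&4&-14\nu\\
&&2\nu^2+12&-2\nu\\
&&&8\nu+15
\end{pmatrix}.
\]
Its leading principal minors are $21$, $17\nu^2+84$, $34\nu^4+372\nu^2+672$, and
\[
272\nu^5-72.5\nu^4+2976\nu^3-69\nu^2+5376\nu+280\,.
\]
The last is positive because $2\nu^j\le\nu^{j+1}+\nu^{j-1}$. For $Q_2$ we have $4.2\,\omega^*-\delta^2H^2=0.17\nu^2+0.42$ and $3.2H^2+\omega=0.1\nu^2+0.3$.

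\textbf{Step 4: uniformity in $\nu$.} Let $m=1+\nu$. Divide the rows and columns of $\mathsf M_\pm$ by $m,m,\sqrt m,m^2$, and those of $\mathsf N_\pm$ by $1,m,m,\sqrt m$. The resulting matrices are positive definite for all $\nu\ge0$, and they converge as $\nu\to\infty$. The limits are positive definite as well, because the minors above have exact degrees $2,4,5,9$ and $0,2,4,5$. The rescaled matrices are therefore uniformly positive definite. The same argument applies to $Q_2$. The completed squares then control $a$ and $b$, and $s=z-H$. Hence
\begin{align*}
Q_0&\ge c\,\big(a^2+b^2+s^2+m^2x^2+m^2y^2+m^4\big)\,,\\
Q_1&\ge c\,\big(|\mathsf b|^2+|\mathsf z|^2+m^2|\mathsf x|^2+m^2|\mathsf y|^2\big)\,,\\
Q_2&\ge c\,\big(|\mathsf B|^2+m^2|\mathsf X|^2+m^2|\mathsf Y|^2\big)\,.
\end{align*}
The sum is at least $c\,\Omega^2$, which proves Proposition \ref{PNalg}.\qed

\begin{thebibliography}{99}

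\bibitem{A99} B. Andrews, \emph{The affine curve-lengthening flow}, J. Reine Angew. Math. 506 (1999), 43--83.

\bibitem{Bernis} F. Bernis, \emph{Integral inequalities with applications to nonlinear degenerate parabolic equations}, in Nonlinear Problems in Applied Mathematics, SIAM, 1996, 57--65.

\bibitem{Blatt} S. Blatt, \emph{Loss of convexity and embeddedness for geometric evolution equations of higher order}, J. Evol. Equ. 10 (2010), 21--27.

\bibitem{Caf1} L. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990), 129--134.

\bibitem{Caf2} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

\bibitem{Caf3} L. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. 44 (1991), 965--969.

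\bibitem{Calabi} E. Calabi, \emph{Hypersurfaces with maximal affinely invariant area}, Amer. J. Math. 104 (1982), 91--126.

\bibitem{CLWZ} X. Chen, H. Li, B. Wang and K. Zheng, \emph{Long-time existence of the Calabi flow on compact K\"ahler surfaces}, arXiv:2612.22487.

\bibitem{Figalli} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{GI} Y. Giga and K. Ito, \emph{Loss of convexity of simple closed curves moved by surface diffusion}, in Topics in Nonlinear Analysis, Birkh\"auser, 1999, 305--320.

\bibitem{HJ} B. Hilder and J. Jansen, \emph{Positivity of solutions to the thin-film equation for $n\ge\frac{87}{38}$}, arXiv:2612.22845.

\bibitem{JPZ} X. Jiang, S. Pan and Y. Zhang, \emph{A fourth-order area-preserving curve flow in centro-equiaffine geometry}, arXiv:2604.14804.

\bibitem{JM} A. J\"ungel and D. Matthes, \emph{An algorithmic construction of entropies in higher-order nonlinear PDEs}, Nonlinearity 19 (2006), 633--659.

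\bibitem{Lunardi} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.

\bibitem{Mal} D. Maldonado, \emph{Harnack's inequality for solutions to the linearized Monge--Amp\`ere operator with lower-order terms}, J. Differential Equations 256 (2014), 1987--2022.

\bibitem{NS} K. Nomizu and T. Sasaki, \emph{Affine Differential Geometry}, Cambridge University Press, 1994.

\bibitem{OWW} L. O'Donnell, G. Wheeler and V.-M. Wheeler, \emph{The gradient flow for entropy on closed planar curves}, arXiv preprint, January 2021.

\bibitem{OAI} OpenAI, \emph{A finite-time singularity of Calabi flow on projective space}, preprint, September 2026, github.com/openai/math.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
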